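# Deciding Dot-depth over Arbitrary Linear Orders

Claude

*Autonomous unpublished manuscript*

**Abstract**

The dot-depth of a language counts the quantifier blocks needed for defining it in first-order logic. We consider words whose positions form an arbitrary linear order, and we prove that over these words every level of the hierarchy is decidable. Given a regular language of countable words and a number $n$, one can decide whether the language is definable in $\Sigma_n$, and whether it is definable in $\mathbb{B}\Sigma_n$. This holds with or without successor, min, and max. More generally, we solve the separation problem for existential monadic languages at all these levels and at all levels of the difference hierarchies, over words and over trees with a meet predicate. As an application, the Borel class of a first-order language of countable words is computable.

## 1 Introduction

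Cohen and Brzozowski [4] classified the star-free languages by their dot-depth. Thomas [22] identified the levels of this classification with the fragments $\Sigma_n$ and $\mathbb{B}\Sigma_n$ of first-order logic, and Brzozowski and Knast [2] showed that there are infinitely many of them. The logical definition makes sense for any kind of word. In each setting, the main question is whether the level of a given regular language can be computed.

The published answers cover only the first few levels. For finite words, $\Sigma_1$ and $\mathbb{B}\Sigma_1$ with successor, min, and max were settled by Pin and Weil [15] and by Knast [10]. Kufleitner and Lauser [11] reproved both results and treated the signatures without min or max. Work of Place and Zeitoun has since reached $\Sigma_4$ and $\mathbb{B}\Sigma_3$ [16, 17, 18]. For $\omega$-words, there are procedures for $\mathbb{B}\Sigma_1$ [12] and for $\mathbb{B}\Sigma_2$ and $\Sigma_3$ [14]. The theory of regular languages extends to words indexed by arbitrary countable linear orders [3]. In this setting, one can decide definability in first-order logic [5], in its two-variable fragment [13], and in $\mathbb{B}\Sigma_1[<]$ [1]. We know of no procedure for a higher level.

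We show that over countable words all levels are decidable (Corollary 17). The underlying result concerns separation. Given two existential monadic sentences, one can decide whether their languages are separated by a sentence of a prescribed level (Corollary 16). This is proved for arbitrary trees, of which linear orders are a special case.

Following Place and Zeitoun [17], we study chains of types along which $\Sigma_n$-formulas are preserved. We consider chains of all lengths at once, and we allow each link to have its own level. The proof has two steps.

First, we characterize the chains that really occur by a few closure rules. The rules mention only formulas of the quantifier rank of the input, although a separator may need a much larger rank. This step combines Keisler's sandwiches [9] with Robinson's construction of generic structures [20].

Second, we show that it suffices to apply the rules to chains with at most two parameters. There they preserve regular sets of chains, and Higman's Lemma [8] shows that their iteration stops.

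Our theorem does not settle the problem for finite words or for $\omega$-words. These classes are not axiomatizable in first-order logic, and our models are built by compactness. The level over all linear orders bounds the level over finite words from above, and it can be larger. For example, over the alphabet $\{a,b\}$, having the factor $ab$ is a $\Sigma_1[<]$-property of finite words, but not of arbitrary words. Section 6 collects our results.

## 2 Preliminaries

**Words and Trees** A *tree* is a non-empty partial order in which the elements below any given element are linearly ordered, and in which any two elements $x,y$ have a greatest lower bound $x\sqcap y$. Trees need not be finite, discrete, or well-founded. Their elements carry labels from a finite alphabet $\Gamma$. A *word* is a labeled tree whose order is linear.

**First-order Logic** The predicate $y=x+1$ says that $x<y$ and that nothing lies in between. The predicates $\min(x)$ and $\max(x)$ say that nothing lies below, respectively above, $x$. We fix a signature $\mathcal C$ with $\{<\}\subseteq\mathcal C\subseteq\{<,+1,\min,\max\}$. Equality, the labels, and the ternary predicate $z=x\sqcap y$ are always available. Over words, the last predicate has a quantifier-free definition, so it makes no difference there.

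The class $\Sigma_0$ consists of the quantifier-free formulas. The class $\Sigma_{j+1}$ consists of the formulas $\exists x_1\cdots\exists x_r\,\neg\theta$ with $r\ge0$ and $\theta\in\Sigma_j$. Up to equivalence, these classes are increasing and closed under conjunction and disjunction. The Boolean closure of $\Sigma_n$ is $\mathbb B\Sigma_n$. The *difference hierarchy* is given by
$$\mathbb D_0\Sigma_n=\{\bot\},\qquad \mathbb D_{m+1}\Sigma_n=\{\theta\wedge\neg\theta'\mid\theta\in\Sigma_n,\ \theta'\in\mathbb D_m\Sigma_n\}.$$
Thus $\mathbb D_1\Sigma_n$ is $\Sigma_n$. A sentence *separates* $L$ from $K$ if it holds in all members of $L$ and in no member of $K$.

**The Input** A language of words or trees is *existential monadic* if it is defined by a sentence $\exists X_1\cdots\exists X_r\,\varphi$, where the $X_i$ are set variables and $\varphi$ is first-order. We fix $n\geq1$ and two such languages $L$ and $K$, with first-order parts $\varphi$ and $\psi$. We regard the $X_i$ as *hidden* unary predicates. They may occur in arbitrary first-order formulas, but never in $\Sigma_j$-formulas.

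A *structure* is a tree with an arbitrary interpretation of all unary predicates, including the labels, min, and max. The predicates $\sqcap$ and $+1$ keep their meaning. We add to $\varphi$ and $\psi$ axioms saying that the labels, min, and max are interpreted correctly. In the case of words, we also add the axiom that the order is linear.

Fix $k\geq1$ which is at least the quantifier rank of $\varphi$, of $\psi$, and of a sentence axiomatizing the structures. Satisfiability of first-order formulas in structures is decidable. This is a consequence of Rabin's Theorem [19]; see [6] for a stronger result.

**Types** Let $F$ be a finite set of variables. We write $(A,F)$ for a structure $A$ in which the variables of $F$ name distinct elements, and we view $F$ as a subset of $A$. The *type* of $(A,F)$ is the set of first-order formulas of rank at most $k$, with free variables in $F$, that hold in it. There are finitely many types over $F$, and they can be computed. A type over $F$ has a *restriction* to every subset of $F$.

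We write $(A,F)\le_j(B,F)$ if every $\Sigma_j$-formula true in $(A,F)$ is true in $(B,F)$. We write $A\preceq_jB$ if $A\subseteq B$ and every $\Sigma_j$-formula with parameters from $A$ has the same truth value in $A$ and in $B$. Two facts are immediate:

- $(A,F)\le_{j+1}(B,F)$ implies $(B,F)\le_j(A,F)$.
- $A\preceq_jB$ implies $(A,F)\le_{j+1}(B,F)$ for all finite $F\subseteq A$.

**Lemma 1.** *Let $j\geq1$, let $(A,F)\le_j(B,F)$, and let $F\subseteq G\subseteq A$ with $G$ finite. There exists $(B',G)$ such that $(A,G)\le_j(B',G)$ and such that $(B',F)$ and $(B,F)$ satisfy the same first-order formulas.*

*Proof.* Take finitely many $\Sigma_j$-formulas true in $(A,G)$, including the inequalities between the variables. Form their conjunction and quantify the variables of $G\setminus F$ existentially. The result is a $\Sigma_j$-formula true in $(A,F)$, and hence in $(B,F)$. Now apply the compactness theorem. □

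## 3 Chains

A *chain* over $F$ is a sequence
$$c=p_0\,j_1\,p_1\cdots j_\ell\,p_\ell\qquad(\ell\geq0)$$
of types $p_i$ over $F$ and *links* $j_i\in\{1,\dots,n\}$, such that all $p_i$ contain the same $\Sigma_0$-formulas. It is *realizable* if there are $(A_i,F)$ of type $p_i$ with
$$(A_0,F)\le_{j_1}(A_1,F)\le_{j_2}\cdots\le_{j_\ell}(A_\ell,F).$$

We use three operations on chains.

- A *restriction* of $c$ is obtained by restricting all its types to a subset of $F$.
- A *subchain* of $c$ is obtained by selecting a non-empty subsequence of its types. Two consecutive selected types are joined by the least link that occurs between them in $c$.
- A *rotation* of $c$ is a chain of the form
$$p_r\,j_{r+1}\cdots j_s\,p_s\ \ g\ \ p_0\,j_1\cdots j_\ell\,p_\ell$$
with $1\le r\le s\le\ell$ and $1\le g<\min\{j_1,\dots,j_s\}$.

A *demand* of $c$ is a formula $\exists y\,\chi(y)$ in the first type $p_0$. A chain $c'$ over $F'\supseteq F$ *fulfills* this demand if $c'$ restricts to $c$ and the first type of $c'$ contains $\chi(x)$ for some $x\in F'$.

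A class $\mathcal S$ of chains is *stable* if it is closed under renaming of variables, restrictions, subchains, and rotations, and if every demand of a chain in $\mathcal S$ is fulfilled by a chain in $\mathcal S$.

**Theorem 2.** *A chain is realizable if and only if it belongs to some stable class.*

The proof does not use that our structures are trees. We start with the easier direction.

**Lemma 3.** *If $c$ is realized by $(A_0,F),\dots,(A_\ell,F)$ and $F\subseteq G\subseteq A_0$ with $G$ finite, then $c$ is the restriction of a realizable chain whose first type is the type of $(A_0,G)$. Moreover, the realizable chains form a stable class.*

*Proof.* For the first claim, apply Lemma 1 to the links from left to right. In particular, demands can be fulfilled. Closure under renaming and restrictions is clear, and closure under subchains follows by transitivity. In the situation of a rotation we have $(A_0,F)\le_{g+1}(A_s,F)$, and therefore $(A_s,F)\le_g(A_0,F)$. □

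For the converse we fix a stable class $\mathcal S$. We work with infinite arrays of types all of whose finite parts lie in $\mathcal S$.

A *diagram* $D$ consists of

- a countable set $X$ of variables,
- a countable linear order $I$ of *indices* with a least element $0$,
- numbers $d(i,i')\in\{1,\dots,n\}$ for all indices $i<i'$, and
- a type $p_i(F)$ over $F$ for every $i\in I$ and every finite $F\subseteq X$.

We require:

1. $d(i,i'')=\min\{d(i,i'),d(i',i'')\}$ whenever $i<i'<i''$.
2. $p_i(G)$ restricts to $p_i(F)$ whenever $F\subseteq G$.
3. $p_{i_0}(F)\,d(i_0,i_1)\,p_{i_1}(F)\cdots d(i_{\ell-1},i_\ell)\,p_{i_\ell}(F)$ is in $\mathcal S$ for all $F$ and all $i_0<\dots<i_\ell$.

For an index $r$, let $D[r]$ be the diagram obtained by deleting the indices below $r$.

A diagram $E$ *extends* $D$ if it contains the variables of $D$, and if some order embedding of the indices of $D$ into those of $E$ preserves the least element, the numbers $d(i,i')$, and the types $p_i(F)$. A sequence $D_0,D_1,\dots$ of successive extensions has a *union*, formed by identifying indices along the embeddings. The union is a diagram, and it extends every $D_t$.

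The atomic formulas in the types $p_0(F)$ interpret all predicates on $X$. We denote this interpretation by $|D|$. If $E$ extends $D$, then $|D|$ is a substructure of $|E|$.

We call $D$ *full* if for every formula $\exists y\,\chi(y)\in p_0(F)$ there is some $x\in X$ with $\chi(x)\in p_0(F\cup\{x\})$.

**Lemma 4.** *Every diagram has a full extension. If $D$ is full, then $|D|$ is a structure, and $(|D|,F)$ has type $p_0(F)$ for all finite $F\subseteq X$.*

*Proof.* Suppose that $\exists y\,\chi(y)\in p_0(F_0)$ has no witness in $X$. We add a new variable $y$. For all $i$ and $F$ we have to choose a type $p_i(F\cup\{y\})$, such that conditions 2 and 3 hold and $\chi(y)\in p_0(F_0\cup\{y\})$. Each choice is made from a finite set, and each requirement involves finitely many choices. By Tychonoff's Theorem it suffices to meet finitely many requirements at a time.

Finitely many requirements involve only a finite set $J\ni0$ of indices and only subsets of $F\cup\{y\}$ for one finite $F\supseteq F_0$. The chain given by $J$ and $F$ has the demand $\exists y\,\chi(y)$, which is fulfilled by some chain in $\mathcal S$. Its witness is not in $F$. We restrict this chain to $F$ together with the witness, and we rename the witness to $y$. The resulting types and their restrictions meet the requirements.

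Thus we can add one witness. Repeating this countably often, so that every formula arising at some stage is eventually treated, gives a sequence with a full union.

Now let $D$ be full. We claim that a formula of rank at most $k$ holds in $(|D|,F)$ if and only if it belongs to $p_0(F)$. This is clear for atomic formulas, and it passes to Boolean combinations. For an existential quantifier, one direction is fullness and the other follows from condition 2. By the choice of $k$, the claim also shows that $|D|$ is a structure. □

Let $\mathcal G_0$ be the class of full diagrams. Let $\mathcal G_{m+1}$ consist of those $D\in\mathcal G_m$ which satisfy $|D|\preceq_{m+1}|E|$ for all their extensions $E\in\mathcal G_m$. We call the members of $\mathcal G_n$ *generic*. The next lemma is the usual construction from infinite forcing [20].

**Lemma 5.** *For every $m\geq0$ the following holds.*

1. *If $D,E\in\mathcal G_m$ and $E$ extends $D$, then $|D|\preceq_m|E|$.*
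2. *The union of a sequence of successive extensions in $\mathcal G_m$ is in $\mathcal G_m$.*
3. *Every diagram has an extension in $\mathcal G_m$.*

*Proof.* Property 1 holds by definition. For $m=0$, property 2 is obvious and property 3 is Lemma 4. Assume both properties for $m$.

"2": Let $D$ be the union of diagrams $D_t\in\mathcal G_{m+1}$. Then $D\in\mathcal G_m$. Let $E\in\mathcal G_m$ extend $D$. Any finitely many parameters from $|D|$ lie in some $|D_t|$, and we have both $|D_t|\preceq_{m+1}|D|$ and $|D_t|\preceq_{m+1}|E|$. Hence $|D|\preceq_{m+1}|E|$.

"3": Start with an extension $D_0\in\mathcal G_m$ of the given diagram. At stage $t$ we consider one $\Sigma_{m+1}$-formula with parameters from $|D_t|$. If it holds in some extension of $D_t$ in $\mathcal G_m$, then we let $D_{t+1}$ be such an extension. Otherwise we set $D_{t+1}=D_t$. We arrange that every $\Sigma_{m+1}$-formula with parameters from the union $D\in\mathcal G_m$ is considered at some stage.

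Let $E\in\mathcal G_m$ extend $D$, and let $\theta$ be the formula of stage $t$. If $\theta$ holds in $|E|$, then it holds in $|D_{t+1}|$ by construction. It then holds in $|D|$, because $|D_{t+1}|\preceq_m|D|$. If $\theta$ holds in $|D|$, then it holds in $|E|$, because $|D|\preceq_m|E|$. Hence $D\in\mathcal G_{m+1}$. □

For $h\geq1$, we say that $E$ *sees $D$ at level $h$* if $E$ has an index $r>0$ such that $d(0,r)=h$ and $E[r]$ extends $D$. We say that $E$ *sees $D$ at level $0$* if $|D|\preceq_0|E|$. In both cases $E$ contains the variables of $D$, and every extension of $E$ sees $D$ at the same level. Rotations allow us to reverse this relation at the cost of one level.

**Lemma 6.** *If $E$ sees $D$ at level $h\geq1$, then some generic diagram extends $D$ and sees $E$ at level $h-1$.*

*Proof.* Let $I$, $d$, and $p_i$ refer to $E$, and let $r$ be as in the definition. By Lemma 5 it suffices to find any diagram which extends $E[r]$ and sees $E$ at level $h-1$. For $h=1$ we can take $E[r]$ itself, since the types of a chain agree on $\Sigma_0$-formulas.

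Let $h\geq2$ and $g=h-1$. The value $d(0,i)$ does not increase with $i$. Hence
$$B=\{i\geq r\mid d(0,i)=h\}$$
is an initial segment of the indices of $E[r]$.

We define a diagram $E^*$ with the same variables as $E$. Its index order consists of a copy $\{\bar b\mid b\in B\}$ of $B$, followed by $I$. Within each of the two parts, the types and the numbers $d$ are taken from $E$. Between the two parts we set
$$d(\bar b,0)=g,\qquad d(\bar b,i)=\min\{g,d(0,i)\}\quad\text{for } i>0.$$
Here $0$ still denotes the least element of $I$.

Condition 1 holds because all values of $d$ within $B$ exceed $g$. Condition 2 is inherited from $E$. For condition 3, consider the copies of a finite set $B_0\subseteq B$ together with a finite set $I_0\subseteq I$. We may assume $B_0\neq\emptyset$. Take the chain of $E$ on the indices $\{0\}\cup B_0\cup I_0$. Rotate it by putting its part from $\min B_0$ to $\max B_0$ in front, with the new link $g$. This is allowed since $d(0,\max B_0)=h>g$. The required chain is a subchain of the result.

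Sending $b\in B$ to $\bar b$, and every other index $i\geq r$ to itself, shows that $E^*$ extends $E[r]$. Indeed, for such $b$ and $i$ we have $d(0,i)\le g<d(0,b)$, and thus
$$d(b,i)=d(0,i)=d(\bar b,i).$$
Finally, the least index of $E^*$ is $\bar r$, and we have $d(\bar r,0)=g$ and $E^*[0]=E$. So $E^*$ sees $E$ at level $g$. □

**Lemma 7.** *If $D$ and $E$ are generic and $E$ sees $D$ at level $h\le n$, then $|D|\preceq_h|E|$.*

*Proof.* For $h=0$ this is the definition. Let $h\geq1$. By Lemma 6, some generic diagram $D'$ extends $D$ and sees $E$ at level $h-1$. Lemma 5 and induction on $h$ give
$$|D|\preceq_n|D'|\qquad\text{and}\qquad|E|\preceq_{h-1}|D'|.$$
Since $E$ contains the variables of $D$, it follows that $|D|\preceq_{h-1}|E|$. Consequently, the truth of a $\Sigma_h$-formula with parameters from $|D|$ passes from $|D|$ to $|E|$, from $|E|$ to $|D'|$, and from $|D'|$ back to $|D|$. □

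*Proof (Theorem 2).* One direction is Lemma 3. For the other, let $c=p_0j_1\cdots j_\ell p_\ell$ be a chain over $F$ in the stable class $\mathcal S$. The suffix of $c$ starting at $p_t$ defines a finite diagram $C_t$ with variables $F$. The diagram $C_{t-1}$ sees $C_t$ at level $j_t$.

Let $D_0$ be a generic extension of $C_0$. Suppose that $D_{t-1}$ is a generic extension of $C_{t-1}$. Then $D_{t-1}$ sees $C_t$ at level $j_t$. By Lemma 6, some generic extension $D_t$ of $C_t$ sees $D_{t-1}$ at level $j_t-1$. Lemma 7 yields $|D_{t-1}|\preceq_{j_t-1}|D_t|$, and hence
$$(|D_{t-1}|,F)\le_{j_t}(|D_t|,F).$$
By Lemma 4, the type of $(|D_t|,F)$ is $p_t$. So $c$ is realizable. □

## 4 Computing the Realizable Chains

For fixed $F$, a chain is a finite word over the finite alphabet of types and links. We can therefore speak of regular sets of chains.

**Theorem 8.** *The realizable chains over the empty set of variables form a regular language, and one can compute an automaton for it.*

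A stable class contains chains of unbounded length over unboundedly many variables. A well-quasi-order will take care of the length, and a decomposition of trees will take care of the variables. The first lemma is a simple case of embedding with a gap condition, cf. [21].

**Lemma 9.** *The chains over $F$ are well-quasi-ordered by the subchain relation.*

*Proof.* We use downward induction on $h$ to prove this for the chains all of whose links are at least $h$. For $h=n+1$ there are only finitely many such chains.

For $h\le n$, cut such a chain at all links equal to $h$. This gives a sequence of blocks whose links are at least $h+1$. By induction and Higman's Lemma [8], every infinite sequence of chains contains a chain $c$ and a later chain $c'$ such that the blocks of $c$ are, in the right order, subchains of distinct blocks of $c'$. The least link between two distinct blocks is $h$. Hence $c$ is a subchain of $c'$. □

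A finite subset $F$ of a structure $A$ is *closed* if it is closed under $\sqcap$. If $F$ is closed and $b\in A$, then $F\cup\{b\}$ is contained in a closed set with at most $|F|+2$ elements. Indeed, the elements $b\sqcap x$ for $x\in F$ are linearly ordered, and $b\sqcap x<b\sqcap x'$ implies $b\sqcap x=x\sqcap x'\in F$. So it suffices to add $b$ and the largest of these elements.

A closed set $F$ cuts $A$ into *regions* $(R,G)$, where $G\subseteq F$ is the *boundary* of $R$. For $F=\emptyset$, the only region is $(A,\emptyset)$. Otherwise there are three kinds.

- The *bottom region* is $\{z\mid z\not>y\}$ with boundary $\{y\}$, where $y$ is the least element of $F$.
- For consecutive elements $x<y$ of $F$ there is a *middle region* $\{x\}\cup\{z\mid z\sqcap y>x,\ z\not>y\}$ with boundary $\{x,y\}$.
- For every $x\in F$ there is a *top region* $\{z\geq x\mid z\sqcap y=x\text{ for all }y\in F\text{ with }y>x\}$ with boundary $\{x\}$.

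In these descriptions we call a boundary point $x$ *lower* and a boundary point $y$ *upper*. In a word, the regions are a prefix, the factors between consecutive positions of $F$, a suffix, and some singletons.

Every element outside $F$ lies in exactly one region. Regions are convex and closed under $\sqcap$, so they are again structures. Each region is defined in $(A,F)$ by a $\Sigma_0$-formula.

**Lemma 10.** *Let $(R,G)$ be a region of $(A,F)$, and let $(R',G)$ have the same type. Substituting $R'$ for $R$ yields a structure $A'$ with the following properties.*

1. *Let $\bar b$ and $\bar b'$ be possibly empty tuples in $R$ and $R'$. If $(R,G,\bar b)$ and $(R',G,\bar b')$ agree on all formulas of rank at most $r$, then so do $(A,F,\bar b)$ and $(A',F,\bar b')$.*
2. *If $G'\supseteq G$ is closed in $R'$, then $F\cup G'$ is closed in $A'$. Each of its regions is a region of $(R',G')$ or one of the remaining regions of $(A,F)$.*
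3. *The $\Sigma_0$-formulas true in $(A',F\cup G')$ are determined by those true in $(A,F)$ and those true in $(R',G')$.*

*Proof.* We may assume $F\neq\emptyset$. Formulas of rank one express that a lower boundary point $x$ is least, that an upper boundary point $y$ is maximal, and, for a middle region, that $z\sqcap y>x$ for all $z\neq x$. Hence $R'$ has the same shape as $R$, and it can be glued to the rest of $A$ along $G$. The result is a tree.

In both $A$ and $A'$, let $z$ be an element of the region outside $G$, and let $z'$ lie outside the region. If $z'$ is above an upper boundary point $y$, then $z\sqcap z'=z\sqcap y$. Otherwise the region has a lower boundary point $x$, and $z\sqcap z'=x\sqcap z'$. Neither of $z$ and $z'$ is a successor of the other.

Thus all atomic relations are determined by the relations within the region and by the relations within the rest of the tree, each taken together with $G$. This gives property 3 and the closedness of $F\cup G'$. The claim about its regions follows by comparing their definitions.

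It also gives property 1. In the Ehrenfeucht–Fraïssé game with $r$ rounds, Duplicator follows her winning strategy inside the region and copies all other moves. □

We call a chain over $F$ *closed* if its types say that $F$ is closed. Since these types agree on $\Sigma_0$-formulas, the regions are defined by the same formulas for all of them. Relativizing a formula to a region does not increase its rank. Hence the type of $(A,F)$ effectively determines the type of each region. Taking these types, and keeping the links, we obtain one chain for each region. We call them the *regions of the chain*.

Let $\mathcal T_0$ be the set of all closed chains with at most two variables. A closed set of this size is linearly ordered, so we may name the variables canonically. For $\mathcal T\subseteq\mathcal T_0$, let $\mathrm{Loc}(\mathcal T)$ be the class of closed chains all of whose regions are in $\mathcal T$.

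A chain $c\in\mathcal T_0$ is *defective for $\mathcal T$* if

- some rotation of $c$ is not in $\mathcal T$, or
- some demand of $c$ is not fulfilled by any chain in $\mathrm{Loc}(\mathcal T)$ with at most four variables.

We define
$$\mathcal T_{t+1}=\{c\in\mathcal T_t\mid\text{no subchain of }c\text{ is defective for }\mathcal T_t\}.$$

**Lemma 11.** *The sets $\mathcal T_t$ are effectively regular, and $\mathcal T_{t+1}=\mathcal T_t$ for some $t$.*

*Proof.* The sets decrease, and they are closed under subchains. By Lemma 9, the sequence becomes stationary.

The set $\mathcal T_0$ is regular. Suppose that $\mathcal T_t$ is recognized by a homomorphism $\eta$ to a finite monoid. We first show that the defective chains form a regular set.

For rotations, an automaton reading $c$ guesses $r$, $s$, and $g$, and it checks the condition on the links. It computes both $\eta(p_r\cdots p_s)$ and $\eta(c)$. From these two values it obtains the image of the rotation under $\eta$.

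For demands, fix a set of at most four variables and the $\Sigma_0$-formulas true of them. Taking a particular region is then a letter-to-letter homomorphism on chains. Hence the corresponding part of $\mathrm{Loc}(\mathcal T_t)$ is a finite intersection of inverse images of $\mathcal T_t$. Having a witness for a given demand is a condition on the first letter, and restriction is again a letter-to-letter homomorphism. So the chains for which this demand is fulfilled form a regular set. Up to equivalence, there are finitely many demands.

Finally, an automaton can guess a subchain of its input, keeping track of the least link since the last selected type, and it can test whether this subchain is defective. All these constructions are effective. □

Since equivalence of automata is decidable, we can compute the stationary value $\mathcal T$ of the sequence. No member of $\mathcal T$ is defective for $\mathcal T$.

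**Lemma 12.** *Every realizable chain in $\mathcal T_0$ belongs to $\mathcal T$.*

*Proof.* Assume that these chains belong to $\mathcal T_t$. Their subchains are realizable, so it suffices to show that no realizable $c\in\mathcal T_0$ is defective for $\mathcal T_t$. The rotations of $c$ are realizable by Lemma 3, and hence they are in $\mathcal T_t$.

Let $c$ be realized by $(A_0,F),\dots,(A_\ell,F)$, and let $b\in A_0$ be a witness for a demand. Choose a closed set $F'\supseteq F\cup\{b\}$ with at most four elements. By Lemma 3, a realizable closed chain $c'$ over $F'$ fulfills the demand.

The relativization of a $\Sigma_j$-formula to a region is again equivalent to a $\Sigma_j$-formula. So the relations $\le_j$ pass to regions, and the regions of $c'$ are realizable. Hence $c'\in\mathrm{Loc}(\mathcal T_t)$. □

**Lemma 13.** *The restrictions of the chains in $\mathrm{Loc}(\mathcal T)$ form a stable class.*

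*Proof.* The class is closed under renaming and restrictions. Subchains and rotations commute with restricting and with taking regions, and $\mathcal T$ is closed under both operations. A demand of a restriction of $c$ is also a demand of $c$. It therefore remains to fulfill a demand $\exists y\,\chi(y)$ of a chain
$$c=p_0j_1\cdots j_\ell p_\ell\in\mathrm{Loc}(\mathcal T)$$
over some set $F$.

Choose arbitrary $(A_i,F)$ of type $p_i$ and a witness $b\in A_0$. Let $(R_0,G)$ be a region containing $b$, and let $(R_i,G)$ be the corresponding region of $(A_i,F)$. The types of these regions form a chain $e\in\mathcal T$.

Let $\chi'(y)$ be a formula of rank at most $k-1$ which specifies all formulas of rank at most $k-1$ true in $(R_0,G,b)$. Then $\exists y\,\chi'(y)$ is a demand of $e$. Since $e$ is not defective, this demand is fulfilled by a chain $e'\in\mathrm{Loc}(\mathcal T)$ over some $G'\supseteq G$, with a witness $b'\in G'$. We may assume $G'\cap F=G$.

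Choose $(R_i',G')$ having the $i$-th type of $e'$. Substitute $R'_i$ for $R_i$ in $A_i$, and call the result $A'_i$. Let $c'$ consist of the types of the $(A_i',F\cup G')$ and the links of $c$. We apply Lemma 10.

- By property 3, the sequence $c'$ is a chain.
- By property 2, it is closed, and each of its regions is a region of $c$ or of $e'$. So $c'\in\mathrm{Loc}(\mathcal T)$.
- By property 1 with $r=k$, it restricts to $c$.
- By property 1 with $r=k-1$, the formula $\chi(b')$ holds in $A_0'$.

Hence $c'$ fulfills the demand. □

*Proof (Theorem 8).* A chain over the empty set is closed, and it is its own only region. If it is realizable, then it is in $\mathcal T$ by Lemma 12. If it is in $\mathcal T$, then it is realizable by Lemma 13 and Theorem 2. Lemma 11 provides the automaton. □

## 5 The Levels of the Hierarchy

We call a chain over the empty set *alternating* if it has the form $p_0\,n\,p_1\cdots n\,p_m$, with $\varphi\in p_i$ for even $i$ and $\psi\in p_i$ for odd $i$. Let $\mathrm{Alt}_n(L,K)$ be the set of realizable alternating chains. By Theorem 8, it is an effectively regular language. Its connection with separation is a standard application of compactness; for finite words, compare [17].

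**Theorem 14.** *For $m\geq0$, these two conditions are equivalent:*

1. *Some sentence in $\mathbb D_m\Sigma_n$ separates $L$ from $K$.*
2. *$\mathrm{Alt}_n(L,K)$ contains no chain with $m$ links.*

*Proof.* By the *theory* of a structure we mean the set of $\Sigma_n$-sentences true in it. We view it as a point of the product space $\{0,1\}^{\Sigma_n}$. By the compactness theorem, the theories of the models of $\varphi$ form a compact set, and so do those of the models of $\psi$.

We prove the following for all compact sets $P$ and $Q$ of theories, by induction on $m$. A sentence in $\mathbb D_m\Sigma_n$ separates $P$ from $Q$ if and only if there is no sequence $T_0\subseteq\dots\subseteq T_m$ which starts in $P$ and alternates between $P$ and $Q$. For $m=0$, both sides say that $P$ is empty. Let $m\geq1$.

Suppose that $\theta\wedge\neg\theta'$ is a separator and that such a sequence exists. All $T_i$ contain $\theta$. Hence $\theta'$ separates $\{T_1,T_3,\dots\}$ from $\{T_2,T_4,\dots\}$. This contradicts the induction hypothesis.

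Conversely, suppose that there is no such sequence. Let $Q'$ be the set of theories in $Q$ which include some member of $P$. It is compact, being a projection of a closed subset of $P\times Q$. By induction, some $\theta'\in\mathbb D_{m-1}\Sigma_n$ separates $Q'$ from $P$. Let $Q''$ be the compact set of theories in $Q$ for which $\theta'$ fails.

Let $T\in P$. Every member of $Q''$ omits some sentence of $T$. By compactness, a finite conjunction $\theta_T$ of sentences from $T$ fails on all of $Q''$. By compactness again, a finite disjunction $\theta$ of such sentences $\theta_T$ holds on all of $P$. Now $\theta\wedge\neg\theta'$ separates $P$ from $Q$. □

**Theorem 15.** *These two conditions are equivalent:*

1. *Some sentence in $\mathbb B\Sigma_n$ separates $L$ from $K$.*
2. *$\mathrm{Alt}_n(L,K)$ is finite.*

*Proof.* "1 ⇒ 2": A Boolean combination of $m$ sentences from $\Sigma_n$ changes its truth value at most $m$ times along a sequence $A_0\le_nA_1\le_n\cdots$. Hence the chains in $\mathrm{Alt}_n(L,K)$ have bounded length.

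"2 ⇒ 1": Apply Theorem 14 with $m$ large enough. □

**Corollary 16.** *Given $n\geq1$, $m\geq0$, and existential monadic languages $L$ and $K$ of words or of trees, one can decide whether $L$ is separable from $K$ in $\Sigma_n$, in $\mathbb D_m\Sigma_n$, and in $\mathbb B\Sigma_n$. If $L$ and $K$ are disjoint, then one can compute the least $n$ admitting a separator in $\Sigma_n$ (or in $\mathbb B\Sigma_n$), together with such a separator.*

*Proof.* The conditions of Theorems 14 and 15 can be checked on an automaton for $\mathrm{Alt}_n(L,K)$.

If $L$ and $K$ are disjoint, rename the hidden predicates so that $\varphi$ and $\psi$ share none. Craig's Interpolation Theorem then gives a first-order separator, so the search through $n=1,2,\dots$ stops. A separator is found by enumerating the sentences of the level in question, since satisfiability is decidable. □

In particular, the level of a first-order sentence $\theta$ is computable relative to any existential monadic class $M$: separate the members of $M$ satisfying $\theta$ from those satisfying $\neg\theta$. Examples are the discrete orders and the dense orders without endpoints. By the Löwenheim–Skolem Theorem, the second example covers words indexed by the rationals.

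A language of countable words is *regular* if it is definable in monadic second-order logic [3].

**Corollary 17.** *For every signature $\{<\}\subseteq\mathcal C\subseteq\{<,+1,\min,\max\}$ and all $n\geq1$ and $m\geq0$, one can decide whether a regular language of countable words is definable in $\Sigma_n[\mathcal C]$, in $\mathbb D_m\Sigma_n[\mathcal C]$, and in $\mathbb B\Sigma_n[\mathcal C]$.*

*Proof.* Colcombet and Sreejith [5] showed that first-order definability of a regular language of countable words is decidable. If the language is not first-order definable, then all answers are negative.

Otherwise we find a defining first-order sentence $\theta$ by enumeration, using that the monadic theory of countable linear orders is decidable [19]. Two first-order sentences agree on all countable words if and only if they agree on all words. So it remains to apply Corollary 16 to $\theta$ and $\neg\theta$. □

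Our last application is topological. The words with set of positions $\mathbb N$, ordered in an arbitrary way, form a closed subspace $W$ of $\{0,1\}^{\mathbb N\times\mathbb N}\times\Gamma^{\mathbb N}$.

**Corollary 18.** *Given a first-order sentence $\theta$ and $n\geq1$, one can decide whether the models of $\theta$ form a $\mathbf\Sigma^0_n$-subset of $W$.*

*Proof.* Let $\mathcal C=\{<\}$. By Vaught [23], an isomorphism-invariant set is $\mathbf\Sigma^0_n$ if and only if it is defined by a $\Sigma_n$-sentence of the infinitary logic $L_{\omega_1\omega}$. If such a sentence agrees with $\theta$ on $W$, then it agrees with $\theta$ on all infinite words, by the downward Löwenheim–Skolem Theorem for $L_{\omega_1\omega}$.

By [7], a first-order sentence which is equivalent to an infinitary $\Sigma_n$-sentence over the models of a first-order theory is equivalent, over these models, to an ordinary $\Sigma_n$-sentence. Hence we have to decide whether $\theta$ is equivalent to a $\Sigma_n$-sentence over the infinite words.

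A word is infinite if and only if some non-empty set of positions lacks a least or a greatest element. This property is existential monadic, so Corollary 16 applies. □

## 6 Summary

Over arbitrary linear orders and trees, the realizable chains of first-order types form the largest stable class. Its part without parameters is a regular language, which is obtained by a terminating sequence of automata constructions. Questions about the level of a language then become questions about the lengths of the words in $\mathrm{Alt}_n(L,K)$, as shown in Table 1. The criteria hold for every $n\geq1$, and for every choice among the predicates successor, min, and max.

| Fragment | $L$ is separable from $K$ if and only if | |
|---|---|---|
| $\Sigma_n$ | $\mathrm{Alt}_n(L,K)$ has no chain with one link | Thm. 14 |
| $\mathbb D_m\Sigma_n$ | $\mathrm{Alt}_n(L,K)$ has no chain with $m$ links | Thm. 14 |
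| $\mathbb B\Sigma_n$ | $\mathrm{Alt}_n(L,K)$ is finite | Thm. 15 |

Table 1: Effective criteria for the levels of the hierarchy.
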